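\documentclass{amsart}
\usepackage{amssymb}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\A{{\mathbb A}}
\def\P{{\mathbb P}}
\def\BB{{\mathfrak B}}
\def\PP{{\mathcal P}}
\def\Oc{{\mathcal O}}
\def\Gal{\mathrm{Gal}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{sect}[thm]{}

\title[Differential equations and Galois groups]
{Differential equations over $\Q$ with algebraically independent solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Let $v=\sum_{i=1}^n v_i\,\partial/\partial x_i$ be a polynomial vector
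field on $\C^n$. By a differential field we mean a field $K\supset\C$ with a
derivation $\partial$ that kills $\C$. A \emph{solution} of $v$ in $K$ is a
point $y\in K^n$ with $\partial y=v(y)$. We say that $v$ has
\emph{independent solutions} if
$$\trdeg_K K(y_1,\dots,y_s)=ns$$
whenever $K$ is a differential field and $y_1,\dots,y_s$ are distinct
solutions in a differential extension of $K$, none of them algebraic over
$K$. In the language of model theory, the set of solutions is then strongly
minimal and strictly disintegrated. The same terms apply to a scalar
equation of order $n$, with $(y,y',\dots,y^{(n-1)})$ in place of $y$.

Individual equations with properties of this kind are known in low order.
Rosenlicht \cite{Rosenlicht} treated $y'=y^3-y^2$. In order $2$ there are the
first Painlev\'e equation \cite{Nishioka} and Painlev\'e equations with
generic parameters \cite{NP}. In order $3$ the equations of the $j$-function
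and of other Fuchsian functions are strongly minimal, and relations among
their solutions come from pairs of solutions \cite{FS,CFN}.

In arbitrary order the known theorems concern generic equations. Answering a
question of Poizat, DeVilbiss and Freitag \cite{DF} proved strong minimality
for equations of large degree with differentially independent coefficients.
Jaoui \cite{J1,J2} proved that a vector field of degree $d\ge2$ on $\C^n$,
$n\ge2$, is strongly minimal, with all relations coming from pairs, provided
that its coefficients are algebraically independent over $\Q$. These
statements do not cover any equation with algebraic coefficients. As far as I
know, no autonomous equation of order greater than $3$ with rational
coefficients and independent solutions has been written down.

We give such equations in every order. We also show that independence is the
typical behavior over $\Q$.

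\begin{thm}
\label{mainex}
Let $n\ge3$, and let $N>24\cdot n!$ be an integer prime to $6$. Then the
equation
$$18\,y^{(n)}=6\,y\,y^{(n-1)}+N\,y^{n-1}y'+y^{n+1}-2 \eqno(1)$$
has independent solutions.
\end{thm}

\begin{thm}
\label{most}
Let $n\ge2$, $d\ge2$ and $R=n\binom{n+d}{d}$. Among the $(2H+1)^R$ vector
fields on $\C^n$ of degree at most $d$ with integer coefficients in $[-H,H]$,
all but $O_{n,d}(H^{R-1/2}\log H)$ have independent solutions.
\end{thm}

\begin{ex}
Let $y(t)$ be any nonconstant solution of
$$18\,y''''=6\,y\,y'''+577\,y^3y'+y^5-2$$
that is holomorphic near $t=0$. By Theorem \ref{mainex} the functions
$y,y',y'',y'''$ are algebraically independent over $\C$. In particular, $y$ is
not algebraic over $\C(t)$. Applying the theorem again, we see that for
distinct small $\tau_1,\dots,\tau_s$ the $4s$ functions $y^{(i)}(t+\tau_j)$,
$0\le i\le3$, are algebraically independent over $\C(t)$.
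\end{ex}

\begin{ex}
Let $\C=K_0\subset K_1\subset\dots\subset K_r$ be differential fields with
$\trdeg(K_{j+1}/K_j)<n$ for all $j$. A solution of (1) that is algebraic over
$K_{j+1}$ is algebraic over $K_j$. Hence no nonconstant solution of (1) can be
reached by solving a succession of equations of order less than $n$.
\end{ex}

Both theorems follow from one criterion (Theorem \ref{main}). It involves only
the Galois action on finitely many algebraic numbers: the zeros of $v$, the
leading coefficients of solutions with a pole, and the Kovalevskaya exponents
of these solutions. We do not decide whether the exceptional vector fields in
Theorem \ref{most} lie in a proper Zariski closed set.

Several ingredients have precedents. The combination of nonresonant singular
points with monodromy, in order to exclude invariant subvarieties, goes back
to Bernstein and Lunts \cite{BL} and to Coutinho and Pereira \cite{CP}. It is
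also used in \cite{J2}. The application of Bott's vanishing theorem in Lemma
\ref{bott} follows \cite{CP}. Galois conjugacy of the singular points of plane
foliations over $\Q$ appears in \cite{CM}. Passing to the leading part for a
system of weights is a standard device for Painlev\'e equations (see
\cite{Nishioka}), and the finiteness of the set of solutions with a pole was
exploited by Eremenko \cite{Eremenko}. Freitag, Jaoui and Moosa \cite{FJM}
showed by model theory that, for autonomous equations, independence of pairs
of solutions implies independence of all tuples. In our situation we obtain
this reduction directly.

Section \ref{poles} contains the definitions and describes the solutions with
a pole. In Section \ref{inv} we prove that a large Galois action rules out
invariant subvarieties over every differential field. The criterion is proved
in Section \ref{sol}. Section \ref{explicit} verifies its hypotheses in the
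two cases above.

\section{Balances and exponents}
\label{poles}

\begin{sect}
\label{setup}
Let $k$ be a subfield of $\C$, let $\bar k$ be its algebraic closure in $\C$,
and put $\Gal(k)=\Gal(\bar k/k)$. Let $n\ge2$. Fix positive integers
$a_1,\dots,a_n$ and $m$, and give $x_i$ the weight $a_i$. Degrees and
homogeneity refer to these weights. The multiplicative group acts on $\A^n$ by
$\lambda\cdot x=(\lambda^{a_i}x_i)$, and we put
$E=\sum a_ix_i\,\partial/\partial x_i$.

Let $v$ be a vector field with $v_i\in k[x_1,\dots,x_n]$ and
$\deg v_i\le a_i+m$. Let $u_i$ be the homogeneous part of $v_i$ of degree
$a_i+m$, and put $u=\sum u_i\,\partial/\partial x_i$. A \emph{balance} is a
nonzero $c\in\C^n$ such that
$$u(c)+E(c)=0 .$$
We write $\BB$ for the set of balances. We call $v$ \emph{regular} if the
origin is the only zero of $u$ and every balance has a nonzero coordinate of
weight $1$. Until the end of Section \ref{sol} we assume that $v$ is regular.

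The $u_i$ then form a regular sequence. Hence each of the vector fields $v$
and $u+E$ has exactly $\prod_i(a_i+m)/a_i>1$ zeros, counted with multiplicity.
The origin is a simple zero of $u+E$: if the coordinates are ordered by
weight, the Jacobian matrix there is triangular with diagonal entries $a_i$.
So $\BB$ is a finite nonempty subset of $\bar k^n$.

For $c\in\BB$ the point $\lambda\cdot c$ is a balance exactly when
$\lambda^m=1$, and the group $\mu_m$ acts freely on $\BB$. We write $b$ for the
number of orbits, so that $\#\BB=bm$. The divergence
$\dv u=\sum\partial u_i/\partial x_i$ is homogeneous of degree $m$, and is
therefore constant on each orbit.
\end{sect}

\begin{sect}
For $c\in\BB$ let $M_c$ be the Jacobian matrix of $u+E$ at $c$. Euler's
identity gives $M_cE(c)=-mE(c)$. Let $\chi_c(r)\in k(c)[r]$ be the
characteristic polynomial of $M_c$ on $\C^n/\C E(c)$. Its roots
$\rho_1,\dots,\rho_{n-1}$ are the (Kovalevskaya) \emph{exponents} of $c$.
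Taking traces, we get
$$\rho_1+\dots+\rho_{n-1}=(\dv u)(c)+m+\sum_i a_i. \eqno(2)$$
\end{sect}

\begin{defn}
\label{large}
We say that $v$ has \emph{large Galois action} over $k$ if the following
conditions hold.
\begin{itemize}
\item[(i)] The zeros of $v$ are simple and form a single $\Gal(k)$-orbit, and
$\dv v$ takes distinct values at distinct zeros.
\item[(ii)] The group $\Gal(k)$ is transitive on $\BB/\mu_m$. The numbers
$(\dv u)(c)$, $c\in\BB$, do not lie in $k$, and their sum is not zero.
\item[(iii)] For each $c\in\BB$ the polynomial $\chi_c$ is irreducible over
$k(c)$. If $n\ge4$ then its Galois group over $k(c)$ is doubly transitive.
\end{itemize}
\end{defn}

From now until the end of Section \ref{sol} we assume that $v$ has large Galois
action. Condition (ii) implies that $b\ge2$.

\begin{lem}
\label{nonres}
For each $c\in\BB$ the numbers $1,\rho_1,\dots,\rho_{n-1}$ are linearly
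independent over $\Q$. The vector field $v$ has exactly $bm+1$ zeros.
\end{lem}

\begin{proof}
Let $G$ be the Galois group of $\chi_c$ over $k(c)$. The space
$$L=\Bigl\{q\in\Q^{n-1}\Bigm|\sum q_j\rho_j\in\Q\Bigr\}$$
is a submodule of the permutation module $\Q^{n-1}$. By (2) and (ii), it does
not contain $(1,\dots,1)$. This gives $L=0$ if $n=2$.

If $n\ge3$ then $G$ is doubly transitive. So $\Q^{n-1}$ is the direct sum of
the trivial line and a nontrivial simple module, which consists of the vectors
with zero sum. If $L\ne0$ then $L$ is the latter module, and
$\rho_1-\rho_2\in\Q$. An element of $G$ that interchanges $\rho_1$ and $\rho_2$
now shows that $\rho_1=\rho_2$. This contradicts the irreducibility of
$\chi_c$. Hence $L=0$.

In particular, $M_c$ is invertible. Thus all $bm+1$ zeros of $u+E$ are simple.
By \ref{setup} and (i), the field $v$ has the same number of zeros.
\end{proof}

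Let $\PP=\bigcup_e\C((z^{1/e}))$ be the field of Puiseux series. We put
$t=z^m/m$ and give $\PP$ the derivation $d/dt=z^{1-m}d/dz$. A point of $\PP^n$
\emph{has a pole} if one of its coordinates has negative order.

\begin{lem}
\label{laurent}
For each $c\in\BB$ there is a solution $\xi_c$ of $v$ whose $i$th coordinate
lies in $z^{-a_i}\bigl(c_i+z\,k(c)[[z]]\bigr)$ for every $i$. The $\xi_c$ are
the only solutions in $\PP$ that have a pole.
\end{lem}

\begin{proof}
Let $x$ be a solution with a pole, and put $r=\max_i(-\ord x_i)/a_i>0$. Then
$x_i=z^{-a_ir}(c_i+\cdots)$ for some $c\ne0$, where dots denote terms of
positive order. We have
$$\frac{dx_i}{dt}=z^{-a_ir-m}(-ra_ic_i+\cdots),\qquad
v_i(x)=z^{-a_ir-mr}(u_i(c)+\cdots).$$
Both $E(c)$ and $u(c)$ are nonzero. Therefore $r=1$ and $c$ is a balance.

The substitution $x_i=z^{-a_i}(c_i+y_i)$ turns the system into
$$z\,\frac{dy}{dz}=M_cy+Q(y)+zS(z,y).$$
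Here $Q$ and $S$ are vectors of polynomials over $k(c)$, and $Q$ vanishes to
order at least two at $y=0$. By Lemma \ref{nonres}, no eigenvalue of $M_c$ is a
positive rational number. So the coefficients of a solution
$y\in z\,k(c)[[z]]^n$ can be found recursively. If two Puiseux solutions of
positive order were different, the lowest term $\beta z^{\nu}$ of their
difference would satisfy $M_c\beta=\nu\beta$. This is impossible.
\end{proof}

\section{Invariant subvarieties}
\label{inv}

\begin{sect}
\label{seid}
Let $K$ be an algebraically closed differential field. We let $\partial$ act
on polynomials and power series through their coefficients. A closed
subvariety of $\A^n_K$ is \emph{invariant} if its ideal is stable under
$\partial+v$. The Zariski closure over $K$ of a solution in an extension of $K$
is invariant. Conversely, the generic point of an irreducible invariant
subvariety is a solution. The same language applies to powers of $\A^n$, with
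$v$ acting on each factor.

We use three facts about a derivation of the coordinate ring of an affine
variety in characteristic zero \cite{S1,S2}. It preserves the ideal of each
irreducible component, it preserves the ideal of the singular locus, and it
extends to the normalization.

A \emph{cone} is a closed subset of $\A^n$ that is stable under the action of
the multiplicative group.
\end{sect}

\begin{lem}
\label{bott}
Let $W\ne\A^n_K$ be a cone of positive dimension whose ideal is stable under
$u$. Then $W$ contains a balance.
\end{lem}

\begin{proof}
The zeros of $u+E$ in $K^n$ are those in $\C^n$, because they are finite in
number. We shall use only that $u$ is homogeneous and has no zero except the
origin. So by the Lefschetz principle we may take $K=\C$.

We may also take $W$ minimal. By \ref{seid}, it is then irreducible and smooth
away from the origin. Suppose that it contains no balance. If $u$ and $E$ were
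proportional at a nonzero point $x\in W$, some $\lambda\cdot x$ would be a
balance. So they are linearly independent on $W\setminus\{0\}$.

Thus $Y=[(W\setminus\{0\})/\C^*]$ is a compact complex orbifold of dimension
$h\ge1$, and $u$ spans a line subbundle $\mathcal F$ of $T_Y$. Let $\mathcal N$
be the normal bundle of $Y$ in $[(\C^n\setminus\{0\})/\C^*]$. It is a nonzero
quotient of $\bigoplus_i\Oc(a_i)$. Hence $\det\mathcal N$ is ample, and
$\int_Yc_1(\mathcal N)^h>0$.

On the other hand, we have Bott's argument \cite{Bott}. The bundle $\mathcal F$
is the restriction of a foliation defined near $Y$ and tangent to $Y$. The Lie
derivative therefore gives a holomorphic partial connection on $\mathcal N$
along $\mathcal F$. So the Atiyah class of $\det\mathcal N$ in
$H^1(Y,\Omega^1_Y)$ comes from $H^1(Y,(T_Y/\mathcal F)^{\vee})$. Since
$T_Y/\mathcal F$ has rank $h-1$, the $h$th power of this class vanishes in
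$H^h(Y,\Omega^h_Y)$. This is a contradiction.
\end{proof}

\begin{sect}
\label{chart}
We embed $\A^n$ in the weighted projective space $\P(1,a_1,\dots,a_n)$, and
write $\bar Z$ for the closure of a subvariety $Z$. A balance $c$ defines a
point $[c]=(0:c)$ at infinity. There are $b$ such points.

Fix $c$, and number the coordinates so that $a_1=1$ and $c_1\ne0$. The formulas
$$x_1=c_1/\sigma,\qquad x_i=(c_i+y_i)/\sigma^{a_i}\quad(2\le i\le n)$$
define an affine chart with coordinates $\sigma,y_2,\dots,y_n$ and origin
$[c]$. Put $y_1=0$ and $\eta=\sigma^mv$. Then $\eta$ is a polynomial vector
field over $k(c)$ on this chart. We have $\eta(\sigma)=\sigma g$ for a
polynomial $g$, and modulo $\sigma$
$$g\equiv-u_1(c+y)/c_1,\qquad \eta(y_i)\equiv u_i(c+y)+a_i(c_i+y_i)g .$$
So $g(0)=1$ and $\eta$ vanishes at $[c]$. On the hyperplane $\sigma=0$ its
linear part is $M_c$ followed by the projection along $E(c)$ onto $y_1=0$. Hence
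the eigenvalues of $\eta$ at $[c]$ are $\rho_0=1,\rho_1,\dots,\rho_{n-1}$.

By Lemma \ref{nonres} and Poincar\'e's formal linearization theorem, there are
formal coordinates $w_0,\dots,w_{n-1}$ over $\C$ in which
$$\eta=\sum_{j=0}^{n-1}\rho_jw_j\,\partial/\partial w_j .$$
Distinct monomials in the $w_j$ are eigenvectors of $\eta$ with distinct
eigenvalues. Every ideal of $K[[w]]$ is closed, so every $\eta$-stable ideal is
generated by monomials. In particular, $(\sigma)=(w_0)$.

Substitution of $\xi_c$ gives a surjection $\C[[w]]\to\C[[z]]$. Its kernel is an
$\eta$-stable prime ideal that does not contain $w_0$. So this kernel is
$$\mathfrak q=(w_1,\dots,w_{n-1}).$$
\end{sect}

\begin{lem}
\label{monomial}
Let $Z\subset\A^n_K$ be an irreducible invariant subvariety with
$0<\dim Z<n$. Then:
\begin{itemize}
\item[(i)] Every irreducible component of $\bar Z\setminus Z$ contains a point
$[c]$ with $c\in\BB$.
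\item[(ii)] If $[c]\in\bar Z$ then the ideal of $\bar Z$ in $K[[w]]$ is generated
by monomials in $w_1,\dots,w_{n-1}$. In particular, $\xi_c$ satisfies the
equations of $Z$.
\end{itemize}
\end{lem}

\begin{proof}
(i) The set $\bar Z\setminus Z$ corresponds to the cone defined by the top
homogeneous parts of the equations of $Z$. This cone has the same dimension as
$Z$. Suppose that an equation $F$ has top part $F_e$ of degree $e$. Since
$m\ge1$, the polynomial $(\partial+v)F$ equals $u(F_e)$ plus terms of degree less
than $e+m$. So the ideal of top parts is $u$-stable, and the same is true of its
minimal primes. Now apply Lemma \ref{bott}.

(ii) The ideal $I\subset K[[w]]$ of $\bar Z$ is stable under
$\sigma^m\partial+\eta$. The operator $\eta$ is invertible on the maximal ideal
of $\C[[w]]$. So this maximal ideal contains an element $\tau$ with
$\eta(\tau)=\sigma^m$. The formula
$$\Phi(F)=\sum_{j\ge0}\frac{(-\tau)^j}{j!}\,\partial^jF$$
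defines a ring automorphism of $K[[w]]$ that is the identity on $\C[[w]]$. It
satisfies $(\sigma^m\partial+\eta)\Phi=\Phi\eta$. Hence $\Phi^{-1}(I)$ is
$\eta$-stable, and so is generated by monomials. As $\Phi$ fixes monomials, $I$
is generated by the same ones. By flatness of completion, $\sigma$ is not a
zero divisor modulo $I$. So the minimal monomial generators do not involve
$w_0$.
\end{proof}

Let $Z_c\subset\A^n_{\C}$ be the Zariski closure of $\xi_c$. It is irreducible,
invariant, of positive dimension and defined over $k(c)$, and
$[c]\in\bar Z_c$. It depends only on $[c]$, because
$\xi_{\zeta\cdot c}(z)=\xi_c(\zeta^{-1}z)$ for $\zeta\in\mu_m$.

\begin{lem}
\label{dichotomy}
Either $Z_c=\A^n$, or $Z_c$ is a curve and $\bar Z_c$ is smooth at $[c]$ with
formal parameter $z$.
\end{lem}

\begin{proof}
Suppose that $Z_c\ne\A^n$. Let $A$ be the local ring of $\bar Z_c$ at $[c]$, and
let $\hat A=\C[[w]]/I$ be its completion. By the definition of $Z_c$, the prime
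$\mathfrak q$ contracts to zero in $A$. Since $A$ is excellent,
$\hat A_{\mathfrak q}$ is a regular local ring, and hence a domain. By Lemma
\ref{monomial}(ii), all associated primes of $I$ lie in $\mathfrak q$. So
$\hat A$ embeds in $\hat A_{\mathfrak q}$, and $I$ is prime. Thus
$I=(w_j\mid j\in J)$ for a nonempty subset $J$ of $\{1,\dots,n-1\}$.

The tangent space of $\bar Z_c$ at $[c]$ is defined over $k(c)$. The linear part
of $\eta$ acts on it with eigenvalues $1$ and $\rho_j$, where $1\le j\le n-1$ and
$j\notin J$. So these $\rho_j$ are the roots of a factor of $\chi_c$ over $k(c)$.
Since $\chi_c$ is irreducible, $J=\{1,\dots,n-1\}$.
\end{proof}

\begin{thm}
\label{minimal}
Each $\xi_c$ is Zariski dense in $\A^n$. For every algebraically closed
differential field $K$, the only irreducible invariant subvariety of $\A^n_K$ of
positive dimension is $\A^n_K$.
\end{thm}

\begin{proof}
Suppose that some $Z_c$ is not $\A^n$. By Lemma \ref{dichotomy} and the
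transitivity in \ref{large}(ii), all the $Z_c$ are curves, conjugate over $k$.
Let $\Gamma$ be the smooth projective model of their union. It has $e$
components, all of the same genus $g$.

By Lemma \ref{monomial}, every point at infinity of one of these curves is some
$[c]$, and the only curve through $[c]$ is $\bar Z_c$. So $\Gamma$ has exactly $b$
points at infinity. The components contain equally many of them, and therefore
$e$ divides $b$.

The field $v$ induces a rational vector field on $\Gamma$ that is nonzero on each
component. At each point at infinity it equals $z^{1-m}d/dz$. At the other
points it is regular, by \ref{seid}. So its divisor of zeros $D$ has degree
$$\deg D=e(2-2g)+b(m-1)\le bm+b<2(bm+1).$$
The divisor $D$ is Galois-invariant and lies over the zeros of $v$. These zeros
form one orbit of size $bm+1$. Hence $bm+1$ divides $\deg D$. If $\deg D=bm+1$
then $e(2-2g)=b+1$. Since $e$ divides $b$, this gives $e=1$ and $b=1$, whereas
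$b\ge2$. Therefore $D=0$.

It follows that the $1$-form $dt$ dual to $v$ is regular on $\Gamma$. The form
$(\dv u)\,dt$ can have poles only at infinity. Near $[c]$ it equals
$$\bigl((\dv u)(c)\,z^{-m}+\text{higher terms}\bigr)\,z^{m-1}dz .$$
The residue theorem gives $\sum_{c\in\BB}(\dv u)(c)=0$, contrary to
\ref{large}(ii). This proves the first assertion.

The monomials in the coordinates of $\xi_c$ are thus linearly independent over
$\C$. They remain linearly independent over $K$ in $K((z))$. So the second
assertion follows from Lemma \ref{monomial}.
\end{proof}

\section{Relations among solutions}
\label{sol}

In this section $X=\A^n_{\C}$. A solution is \emph{nonconstant} if it is not a
zero of $v$ or, equivalently, if it does not lie in $\C^n$.

\begin{lem}
\label{graph}
Let $s\ge1$, and let $Z\subset X^s\times X$ be an irreducible invariant
subvariety. Suppose that $Z\to X^s$ is dominant and generically finite, and that
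$Z\to X$ is dominant. Suppose also that $X^s$ has no invariant hypersurface.
Then $Z$ is the graph of a polynomial map $X^s\to X$.
\end{lem}

\begin{proof}
Let $W$ be the normalization of $X^s$ in $\C(Z)$. The last projection gives an
$n$-tuple $x$ of rational functions on $W$. Let $D'$ be a prime divisor of $W$,
and let $D$ be its image in $X^s$. Since $D$ is not invariant, the vector field
on $X^s$ is transversal to $D$ at a general point. Near such a point we choose
analytic coordinates $(t,p)$, with $p\in\C^{ns-1}$, in which $D=\{t=0\}$ and the
vector field is $\partial/\partial t$. Then $(t^{1/e},p)$ are coordinates near a
general point of $D'$, where $e$ is the ramification index.

Suppose that $x$ has a pole along $D'$. For general fixed $p$, the expansion of
$x$ in powers of $t^{1/e}$ is a solution in $\PP$ with a pole. By Lemma
\ref{laurent} there are only finitely many such solutions. So $x$ does not
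depend on $p$, and the map $x$ has rank at most $1$. This is impossible, since
$Z\to X$ is dominant and $n\ge2$.

Hence $x$ is regular on $W$, and $W$ is the normalization of $Z$. By \ref{seid},
the vector field is regular on $W$. But $\partial/\partial t$ is not regular in
the coordinates $(t^{1/e},p)$ unless $e=1$. So $W\to X^s$ is unramified in
codimension one. By purity it is finite \'etale. Since $X^s$ is simply
connected, it is an isomorphism.
\end{proof}

\begin{lem}
\label{aut}
The identity is the only polynomial automorphism of $X$ that preserves $v$.
\end{lem}

\begin{proof}
The group of such automorphisms permutes the solutions in $\PP$ that have a
pole. These are the $\xi_c$. They are Zariski dense, so the action is free and
the group is finite.

Suppose that the group contains an element $\psi$ of prime order $\ell$. The
fixed locus of $\psi$ is a proper invariant subvariety. By Theorem
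\ref{minimal}, it is finite. By Smith theory \cite[Ch.~III]{Bredon}, the fixed
locus of a group of order $\ell$ on $\C^n$ has the $\F_\ell$-cohomology of a
point. So it is a single point.

However, $\psi$ permutes the zeros of $v$ and preserves the trace of the linear
part of $v$ at a zero. This trace is the value of $\dv v$. By \ref{large}(i),
$\psi$ fixes all $bm+1>1$ zeros, a contradiction.
\end{proof}

\begin{prop}
\label{overC}
Any $s$ distinct nonconstant solutions of $v$ in a differential field generate
a field of transcendence degree $ns$ over $\C$.
\end{prop}

\begin{proof}
For $s=1$ this is Theorem \ref{minimal}. Assume the assertion for at most $s$
solutions, and suppose that it fails for $y_0,y_1,\dots,y_s$.

Step 1. The generic point of an irreducible invariant subvariety of $X^s$ is an
$s$-tuple of solutions. By the induction hypothesis, the dimension of the
subvariety is a multiple of $n$. As $n\ge2$, there is no invariant hypersurface
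in $X^s$.

Any $s$ of the $y_j$ form a generic point of $X^s$. The remaining one has
transcendence degree less than $n$ over them. By Theorem \ref{minimal}, it is
algebraic over them. Lemma \ref{graph} now provides polynomial maps $\psi$ and
$\psi'$ with
$$y_0=\psi(y_1,y_2,\dots,y_s),\qquad y_1=\psi'(y_0,y_2,\dots,y_s).$$
Since $(y_1,\dots,y_s)$ is generic, $\psi$ sends every $s$-tuple of solutions to
a solution. For the same reason $\psi$ and $\psi'$ are mutually inverse as
functions of the first argument.

Step 2. Suppose that $s=1$. Then $\psi$ is an automorphism of $X$ that preserves
$v$. Lemma \ref{aut} gives $y_0=y_1$, a contradiction.

Step 3. Suppose that $s\ge2$. For $p\in X^{s-1}$ let $\varphi_t(p)$ be the tuple
of Taylor series solutions with initial value $p$. Fix $c\in\BB$. Then
$\psi(\xi_c,\varphi_t(p))$ is a solution in $\PP$. It has a pole, because $\psi'$
recovers $\xi_c$ from it and $\varphi_t(p)$. So it belongs to the finite set of
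Lemma \ref{laurent}. Its coefficients are polynomials in $p$, and therefore they
do not depend on $p$.

Thus $\psi(\xi_c,\varphi_t(p))=\xi_{c'}$ in $\C[p]((z))^n$ for some $c'\in\BB$.
Substituting $p=\varphi_{-t}(q)$, we get $\psi(\xi_c,q)=\xi_{c'}$ for all
$q\in X^{s-1}$. Since $\xi_c$ is Zariski dense, $\psi$ depends only on its first
argument. So $y_0$ is a polynomial in $y_1$. This contradicts the induction
hypothesis for the pair $y_0,y_1$.
\end{proof}

\begin{thm}
\label{main}
Let $n\ge2$, and let $v$ be a regular polynomial vector field on $\C^n$ that has
large Galois action over a subfield $k$ of $\C$. Then $v$ has independent
solutions.
\end{thm}

\begin{proof}
Let $y_1,\dots,y_s$ be distinct solutions in an extension of a differential
field $K$, none of them algebraic over $K$. We may assume that $K$ is
algebraically closed. Let $Z\subset\A^{ns}_K$ be the Zariski closure of
$(y_1,\dots,y_s)$. It is defined over a subfield $K_0$ of $K$ that is finitely
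generated over $\C$.

For each $r\ge1$ the variety $Z^r$ is irreducible and invariant. Its generic
point consists of $rs$ solutions, none of them algebraic over $K$. Those that
come from one factor are distinct by assumption. Those that come from different
factors are distinct because the factors are independent over $K$. Proposition
\ref{overC} gives
$$rns\le\trdeg_{\C}K_0+r\dim Z .$$
Letting $r$ tend to infinity, we obtain $\dim Z=ns$.
\end{proof}

\section{Explicit equations}
\label{explicit}

\begin{proof}[Proof of Theorem \ref{mainex}]
Put $x_i=y^{(i-1)}$, $a_i=i$, $m=1$ and $k=\Q$. The vector field of (1) is given
by $v_i=x_{i+1}$ for $i<n$ and
$$18\,v_n=6x_1x_n+Nx_1^{n-1}x_2+x_1^{n+1}-2 .$$
Its leading part $u$ is obtained by deleting the term $-2$, and vanishes only at
the origin. Since $n\ge3$, we have $\dv v=\dv u=x_1/3$. We check the hypotheses
of Theorem \ref{main}.

Step 1. The zeros of $v$ are the points $(\alpha,0,\dots,0)$ with
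$\alpha^{n+1}=2$. They are simple and conjugate over $\Q$, and $x_1/3$ separates
them. This is \ref{large}(i).

Step 2. The equations of a balance give $c_i=(-1)^{i-1}(i-1)!\,\gamma$, where
$\gamma=c_1$ is a root of
$$f(T)=T^n-NT^{n-1}+(-1)^{n-1}(n-1)!\,(6T+18n).$$
Since $\gamma\ne0$, the field $v$ is regular. Perron's criterion
\cite[Ch.~2]{Prasolov} says that a polynomial
$T^n+f_1T^{n-1}+\dots+f_n\in\Z[T]$ is irreducible if $f_n\ne0$ and
$|f_1|>1+|f_2|+\dots+|f_n|$. It applies to $f$, because
$$N>24\cdot n!\ge1+(n-1)!\,(6+18n).$$
So the $n$ balances are conjugate. The numbers $(\dv u)(c)=\gamma/3$ are
irrational, and their sum is $N/3\ne0$. This is \ref{large}(ii).

Step 3. Put $P_j(r)=(r-1)(r-2)\cdots(r-j)$, with $P_0=1$. The first $n-1$ rows of
$r-M_c$ annihilate the vector $(P_0(r),\dots,P_{n-1}(r))$. Applying the last row
to this vector, we get
$$\det(r-M_c)=P_n(r)-\frac{\gamma}{3}P_{n-1}(r)
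-\frac{N\gamma^{n-1}}{18}(r-1)-\frac{\partial u_n}{\partial x_1}(c).$$
This polynomial equals $(r+1)\chi_c(r)$. Subtracting its value at $r=-1$, which
is zero, and dividing by $r+1$, we obtain
$$\chi_c(r)=A(r)-\frac{\gamma}{3}B(r)-\frac{N\gamma^{n-1}}{18}, \eqno(3)$$
where
$$A=\frac{P_n(r)-P_n(-1)}{r+1},\qquad B=\frac{P_{n-1}(r)-P_{n-1}(-1)}{r+1}$$
are monic polynomials over $\Z$ of degrees $n-1$ and $n-2$.

We have $f\equiv T^{n-1}(T-N)\pmod 6$, and $N$ is prime to $6$. By Hensel's
lemma, the field $\Q(c)=\Q(\gamma)$ has embeddings in $\Q_2$ and in $\Q_3$ under
which $\gamma$ is a unit.

Over $\Q_2$ the constant term of (3) has valuation $-1$, and the other
coefficients are integral. So the Newton polygon is a single segment of slope
$1/(n-1)$. Hence $\chi_c$ is irreducible over $\Q_2$, and therefore over
$\Q(\gamma)$.

Now let $n\ge4$. Over $\Q_3$ the constant term of (3) has valuation $-2$. The
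coefficient of $r^{n-2}$ has valuation $-1$, and the coefficients between these
two have valuation at least $-1$. So the Newton polygon has vertices $(0,-2)$,
$(n-2,-1)$ and $(n-1,0)$. Hence over $\Q_3$ the polynomial $\chi_c$ is the
product of a linear factor and an irreducible factor of degree $n-2$. Thus its
Galois group over $\Q(\gamma)$ has a subgroup that fixes one root and is
transitive on the others. Being transitive, the group is doubly transitive. This
is \ref{large}(iii).
\end{proof}

\begin{rem}
Only Step 1 involves the term $-2$. It may be replaced by any polynomial
$S(y,y',\dots,y^{(n-1)})$ over $\Q$ of weighted degree at most $n$ such that
$T^{n+1}+S(T,0,\dots,0)$ is irreducible over $\Q$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{most}]
Put $a_1=\dots=a_n=1$, $m=d-1$ and $k=\Q$. We identify the vector fields of
degree at most $d$ with the points of $\A^R$. Let $U\subset\A^R$ be the Zariski
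open set on which $v$ is regular and the following conditions hold.
\begin{itemize}
\item[(a)] The zeros of $v$ are simple, and $\dv v$ separates them.
\item[(b)] The balances are simple zeros of $u+E$. The numbers $(\dv u)(c)$ are
not all equal, and their sum is not zero.
\item[(c)] No $\chi_c$ has a multiple root.
\end{itemize}

Condition (a) holds for $v_i=\lambda_i(x_i^d-1)$ with general $\lambda_i$.
Condition (b) holds for $u_i=-x_i^d$. Indeed, the balances are then the nonzero
vectors with coordinates in $\{0\}\cup\mu_m$. They are simple, and
$(\dv u)(c)=-dj$, where $j$ is the number of nonzero coordinates of $c$.

The variety of pairs $(v,p)$ with $v(p)=0$ is an affine bundle over $\A^n$. The
variety of pairs $(v,c)$ with $c\in\BB$ is an affine bundle over
$\A^n\setminus\{0\}$. So both are absolutely irreducible. In the fiber over
$c=(1,0,\dots,0)$, the coefficients of $x_1^{d-1}x_j$ in $u_i$ for $i,j\ge2$ are
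free parameters. Up to the addition of the identity matrix, they are the entries
of $M_c$ on $\C^n/\C E(c)$. The characteristic polynomial of a generic matrix is
separable and has the full symmetric group as its Galois group. In particular,
(c) holds for general $v$, and $U$ is not empty.

The zeros, the balances, and the pairs formed by a balance and one of its
exponents define three finite \'etale covers of $U$ over $\Q$. Let $G$ be the
Galois group of their common Galois closure. We have just seen that $G$ is
transitive on the zeros and on the balances, and that the stabilizer of a
balance induces all permutations of its exponents.

By Hilbert's irreducibility theorem \cite[Sect.~3.3]{Serre}, for all
$v\in U(\Q)$ outside a thin set, $\Gal(\Q)$ acts on the three fibers through the
whole of $G$. For such $v$ the numbers $(\dv u)(c)$ are conjugate and not all
equal, so they are irrational. Thus $v$ has large Galois action over $\Q$, and
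Theorem \ref{main} applies. Finally, by Cohen's theorem
\cite[Sect.~3.4]{Serre}, a thin subset of $\Q^R$ contains $O(H^{R-1/2}\log H)$
integer points with coordinates in $[-H,H]$.
\end{proof}

\end{document}
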